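\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label={\upshape(\arabic*)},leftmargin=2pc}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\tr}{\mathcal{T}}
\newcommand{\pre}[2]{{}^{#1}#2}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\markdef}[1]{\textbf{#1}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\EM}{EM}
\DeclareMathOperator{\Mod}{Mod}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}{Claim}[theorem]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

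\title[Complete isomorphism relations]{Complete isomorphism relations at uncountable cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a cardinal $\lambda$ of uncountable cofinality with $2^{<\lambda}=\lambda$, and a countable complete first-order theory $T$. We prove the following in $\ZFC$.
\begin{enumerate}
\item If $T$ is unstable, then every $\lambda$-analytic equivalence relation reduces continuously to isomorphism between models of $T$ of size $\lambda$.
\item If $\lambda>2^{\aleph_0}$ is regular and $T$ is not strictly stable, then this isomorphism relation is bianalytic when $T$ is classifiable, and is a complete $\lambda$-analytic equivalence relation otherwise.
\end{enumerate}
In particular, the question whether isomorphism of graphs or of dense linear orders can consistently fail to be complete has a negative answer.
\end{abstract}

\maketitle
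\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Generalized descriptive set theory treats the structures of an uncountable size $\lambda$ as points of a topological space, and compares classification problems by means of definable reductions. Since the work of Friedman, Hyttinen, and Kulikov~\cite{FHK14}, one of its main aims has been to match the complexity of the isomorphism relation $\cong^\lambda_T$ on the models of a theory $T$ with the position of $T$ in Shelah's classification~\cite{She90}. All these relations are $\lambda$-analytic. Thus the most that one can ask is that $\cong^\lambda_T$ be \emph{complete}, that is, that every $\lambda$-analytic equivalence relation reduce to it. This paper is about when that happens.

For countable structures it never does, because isomorphism classes are Borel.

\begin{theorem}[See~\cite{FS89}]\label{thm:classical}
Every isomorphism relation on countable structures is Borel reducible to isomorphism of countable linear orders. The latter is not a complete analytic equivalence relation.
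\end{theorem}

In the constructible universe, uncountable structures behave very differently.

\begin{theorem}[Hyttinen--Kulikov~\cite{HK15}, Hyttinen--Kulikov--Moreno~\cite{HKM20}]\label{thm:L}
Assume $V=L$, and let $\lambda$ be the successor of an uncountable regular cardinal. Then isomorphism of dense linear orders of size $\lambda$ is complete. Moreover, for every countable theory $T$ the relation $\cong^\lambda_T$ is either bianalytic or complete.
\end{theorem}

Completeness results were also obtained at certain large cardinals~\cite{AHKM19,HKM20} and in forcing extensions~\cite{FMR20,FMR21}. These arguments use a reflection principle to reduce a given relation to an equivalence modulo the nonstationary ideal. They leave open whether, for regular $\lambda=2^{<\lambda}>\omega$, it is consistent that isomorphism of graphs or of dense linear orders is \emph{not} complete (see~\cite{HK15,KLLS16}). Without reflection principles, it was known that $\cong^\lambda_T$ is not bianalytic for unstable $T$~\cite{FHK14}, and that at suitable successor cardinals classifiable theories reduce to non-classifiable ones~\cite{Mor23}.

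We show that no additional hypothesis is needed. The result covers all unstable theories, and singular cardinals as well.

\begin{theorem}\label{thm:main}
Suppose that $2^{<\lambda}=\lambda$ and $\cof(\lambda)>\omega$. Let $T$ be a countable complete theory satisfying one of the following:
\begin{enumerate}
\item $T$ is unstable;
\item $T$ is superstable with OTOP;
\item $T$ is superstable with DOP, and $\cof(\lambda)>2^{\aleph_0}$.
\end{enumerate}
Then every $\lambda$-analytic equivalence relation is continuously reducible to $\cong^\lambda_T$.
\end{theorem}

This applies to dense linear orders, random graphs, atomless Boolean algebras, and real closed fields. Recall that $T$ is \emph{classifiable} if it is superstable and has neither DOP nor OTOP, and \emph{strictly stable} if it is stable but not superstable. We obtain a $\ZFC$ form of the dichotomy in Theorem~\ref{thm:L}.

\begin{theorem}\label{thm:gap}
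Let $\lambda=2^{<\lambda}>2^{\aleph_0}$ be regular, and let $T$ be a countable complete theory which is not strictly stable. If $T$ is classifiable, then $\cong^\lambda_T$ is bianalytic and not complete. Otherwise it is complete.
\end{theorem}

Strictly stable theories have to be left out: for one of them, completeness is independent of $\ZFC$~\cite{HK15}.

One ingredient of our proof is a pigeonhole principle that also appears in the analysis of generalized Baire classes by Motto Ros and Pitton~\cite{MRP24}. They show that limits of uncountable cofinality never lead out of the finite levels of the Borel hierarchy, because a natural number attached to the terms of such a limit is constant on a cofinal set~\cite[Proposition 4.6 and Corollary 6.4]{MRP24}. For them this is an obstruction, and it leads them to limits indexed by finite, possibly labelled, subsets of $\lambda$. We use it as a tool, taking labelled finite sets as the \emph{terms} of a long limit. The proof has three steps.
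\begin{enumerate}[label={\upshape(\alph*)}]
\item A long limit of finite combinations of approximate witnesses for an equivalence relation $E$ is a finite combination of true witnesses. This gives a labelled tree which depends continuously on a point, while its isomorphism type depends only on the $E$-class of that point (Section~\ref{sec:chains}).
\item The tree is turned into a linear order in which all monotone sequences of length $\cof(\lambda)$ can be described (Section~\ref{sec:orders}).
\item The same stabilization, applied to Skolem terms, shows that an isomorphism between Ehrenfeucht--Mostowski models carries the labels along one branch to finitely many branches of the other tree (Sections~\ref{sec:models} and~\ref{sec:completeness}).
\end{enumerate}

Some ingredients have a longer history. Inverse limits of groups built freely on the levels of a tree have been used to control automorphism groups; see~\cite{STV93,LS14}. Coloured trees serve as an intermediate step in~\cite{HK15,Mor23}. Coding stationary sets by the cofinalities of cuts, and reading them off an Ehrenfeucht--Mostowski model, is a method of Shelah~\cite[Chapter VIII]{She90}; see also~\cite{HT91,FHK14}.

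\section{Preliminaries}

We work in $\ZFC$. From now on $\lambda$ is a cardinal with $2^{<\lambda}=\lambda$ whose cofinality $\mu$ is uncountable. Every sequence in $\pre{<\mu}{\lambda}$ is bounded in $\lambda$, so $|\pre{<\mu}{\lambda}|=\lambda$. The length of a sequence $t$ is denoted by $\lh(t)$. Limit ordinals are nonzero.

\subsection{Analytic relations and spaces of models}

The space $\pre{\mu}{\lambda}$ carries the bounded topology, in which a basic neighborhood of $x$ is obtained by fixing $x\res\alpha$ for some $\alpha<\mu$. A subset of a space $Y$ is \markdef{$\lambda$-analytic} if it is the projection of a closed subset of $Y\times\pre{\mu}{\lambda}$. It is \markdef{bianalytic} if both it and its complement are $\lambda$-analytic. For regular $\lambda$ these are the classes $\Sigma^1_1$ and $\Delta^1_1$ of~\cite{FHK14}.

For a countable vocabulary $\tau$, let $\Mod^\lambda_\tau$ be the space of $\tau$-structures with universe $\lambda$. A basic neighborhood is obtained by fixing the restrictions to some $\xi<\lambda$ of all relations and of the graphs of all functions. Isomorphism on the models of $T$ in this space is denoted by $\cong^\lambda_T$. A \markdef{reduction} of $E$ to $F$ is a map $f$ such that $x\mathrel{E}y\iff f(x)\mathrel{F}f(y)$. We call $\cong^\lambda_T$ \markdef{complete} if every $\lambda$-analytic equivalence relation on $\pre{\mu}{\lambda}$ has a $\lambda^+$-Borel measurable reduction to it. Our reductions will be continuous.

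\subsection{Cuts and step functions}

A \markdef{cut} of a linear order $J$ is a partition of $J$ into a nonempty initial segment, its left side, and a nonempty final segment, its right side. The \markdef{character} of the left side is its cofinality, and that of the right side is its coinitiality. A cut is a \markdef{gap} if both characters are infinite, and a \markdef{countable gap} if both are equal to $\omega$. A strictly monotone sequence \markdef{tends to} a cut if it is increasing and cofinal in the left side, or decreasing and coinitial in the right side. We say that a right side \emph{begins with} $G$ if $G$ is an initial segment of it, and that a left side \emph{ends with} $G$ if $G$ is a final segment of it.

Let $\nu$ be regular and uncountable, let $X\subseteq\nu$ be unbounded, and let $(j_\alpha)_{\alpha\in X}$ be strictly monotone in $J$. If $\delta<\nu$ is a limit point of $X$, the \markdef{$\delta$-th cut} of the sequence is the cut to which $(j_\alpha)_{\alpha\in X\cap\delta}$ tends. The side containing these points is the \markdef{near side}, and has character $\cof(\delta)$. The other one is the \markdef{far side}.

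\begin{remark}\label{rem:club}
Suppose that two strictly increasing sequences, indexed by unbounded subsets of $\nu$, generate the same initial segment of $J$. Then their $\delta$-th cuts agree for club many $\delta$: take $\delta$ closed under the two functions witnessing that each sequence is cofinal in the other. The same holds for decreasing sequences. In particular, this applies to a sequence and any unbounded subsequence.
\end{remark}

Let $U\subseteq J$ be convex. A map $h\colon U\to2$ is a \markdef{step function} if there is a finite set of points, its \emph{breakpoints}, such that $h$ is constant on every convex subset of $U$ avoiding them. The following is immediate.

\begin{remark}\label{rem:step}
If $U$ meets both sides of a gap, then every step function on $U$ is constant on some convex set which meets both sides of that gap.
\end{remark}

\subsection{Ehrenfeucht--Mostowski models}

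\begin{definition}\label{def:template}
An \markdef{ordering template} for $\tau$ consists of a vocabulary $\tau_1\supseteq\tau$, a number $1\le m<\omega$, an $L_{\infty\infty}(\tau)$-formula $\varphi$ in two $m$-tuples of variables, and a $\tau_1$-structure $\EM_1(J)$ for each nonempty linear order $J$, such that:
\begin{enumerate}
\item $\EM_1(J)$ is generated by $m$-tuples $\bar a_j$, for $j\in J$;
\item for $j_0<\dots<j_{n-1}$, the quantifier-free type of $(\bar a_{j_0},\dots,\bar a_{j_{n-1}})$ depends only on $n$, and in particular not on $J$;
\item in the $\tau$-reduct $\EM(J)$ of $\EM_1(J)$, for distinct $j,j'$ we have $\varphi(\bar a_j,\bar a_{j'})$ if and only if $j<j'$.
\end{enumerate}
Its \markdef{size} is $|\tau_1|+\aleph_0$. It is a template \markdef{for $T$} if every $\EM(J)$ is a model of $T$.
\end{definition}

Order isomorphisms induce isomorphisms of the structures $\EM_1(J)$. If $J'\subseteq J$, we identify $\EM_1(J')$ with the substructure of $\EM_1(J)$ generated by $\{\bar a_j\mid j\in J'\}$. All we use about $\varphi$, besides (3), is that $\tau$-isomorphisms preserve it.

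\begin{theorem}[{Shelah~\cite[Chapters VIII, X, and XII]{She90}; see also~\cite{HT91,Mor23}}]\label{thm:templates}
Let $T$ be a countable complete theory. If $T$ is unstable, or superstable with OTOP, then it has a countable ordering template. If $T$ is superstable with DOP, then it has an ordering template of size at most $2^{\aleph_0}$.
\end{theorem}

For unstable $T$ this is the usual construction: $\varphi$ is a first-order formula with the order property, and one takes the Skolem hull of an indiscernible sequence ordered by $\varphi$.

\section{Long limits of finite chains}\label{sec:chains}

Fix a $\lambda$-analytic equivalence relation $E$ on $\pre{\mu}{\lambda}$, and a closed set $C\subseteq(\pre{\mu}{\lambda})^3$ such that $x\mathrel{E}y\iff\exists z\,(x,y,z)\in C$. For $\alpha\le\mu$ let
\[
C_\alpha=\{(x\res\alpha,y\res\alpha,z\res\alpha)\mid(x,y,z)\in C\}.
\]
Thus $C_\mu=C$. Since $E$ is reflexive, $|C_\alpha|=\lambda$ for $0<\alpha<\mu$.

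Let $\ZZ[A]$ be the free abelian group with basis $\{[a]\mid a\in A\}$, viewed as the group of finitely supported functions from $A$ to $\ZZ$. The elements of $\ZZ[C_\alpha]$ are called \markdef{chains}. Define a homomorphism $\partial\colon\ZZ[C_\alpha]\to\ZZ[\pre{\alpha}{\lambda}]$ by
\[
\partial[(x,y,z)]=[y]-[x].
\]
For $\alpha\le\beta\le\mu$, restriction to $\alpha$ extends linearly to maps $\ZZ[C_\beta]\to\ZZ[C_\alpha]$ and $\ZZ[\pre{\beta}{\lambda}]\to\ZZ[\pre{\alpha}{\lambda}]$. We denote both by $c\mapsto c|_\alpha$. They commute with $\partial$. A sequence $(c_\alpha)_{\alpha<\delta}$ with $c_\alpha\in\ZZ[C_\alpha]$ is \markdef{coherent} if $c_\beta|_\alpha=c_\alpha$ whenever $\alpha\le\beta<\delta$.

The next lemma uses the same pigeonhole principle as~\cite[Proposition 4.6]{MRP24}, with the size of the support in place of the Borel rank.

\begin{lemma}\label{lem:limit}
For every coherent sequence $(c_\alpha)_{\alpha<\mu}$ there is $c\in\ZZ[C]$ such that $c|_\alpha=c_\alpha$ for all $\alpha<\mu$.
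\end{lemma}

\begin{proof}
If $\alpha\le\beta$, every element of $\supp(c_\alpha)$ is the restriction of an element of $\supp(c_\beta)$. Hence the natural numbers $|\supp(c_\alpha)|$ are non-decreasing in $\alpha$. Since $\mu$ is regular and uncountable, they have a constant value $n$ from some $\alpha_0$ on. For $\alpha_0\le\alpha\le\beta$, restriction is then a bijection from $\supp(c_\beta)$ to $\supp(c_\alpha)$, and so it preserves coefficients. The supports therefore form $n$ increasing threads. The union of each thread belongs to $C$, because $C$ is closed. Let $c$ be the combination of these $n$ points with the corresponding coefficients. Then $c|_\alpha=c_\alpha$ for $\alpha\ge\alpha_0$, and by coherence for all $\alpha$.
\end{proof}

We now arrange sequences of chains in a countably branching tree. Well-order each $C_\alpha$, for $\alpha<\mu$, and place these orders one after the other. This identifies $C_\alpha$ with an interval of ordinals $[\theta_\alpha,\theta_{\alpha+1})$, where $(\theta_\alpha)_{\alpha\le\mu}$ is continuous and strictly increasing, and $\theta_0=0$. Let $\tr$ be the set of all $t\in\pre{<\theta_\mu}{\ZZ}$ whose support meets each of these intervals in a finite set. Its elements are called \markdef{nodes}. The set $\tr$ has size $\lambda$ and is closed under initial segments, and $t{}^\smallfrown n\in\tr$ for all $t\in\tr$ and $n\in\ZZ$.

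A \markdef{branch} is a function $b\colon\theta_\mu\to\ZZ$ all of whose proper initial segments are nodes. The zero branch is denoted by $\mathbf 0$. A node of length $\theta_\delta$ is the same thing as a sequence of chains $(c_\alpha)_{\alpha<\delta}$, not necessarily coherent, and a branch is such a sequence of length $\mu$.

Order $\tr$ linearly by setting $t<t'$ if $t\subsetneq t'$, or if $t(\xi)<t'(\xi)$ at the first place $\xi$ where they differ. The set of extensions of any node is convex.

\begin{definition}\label{def:label}
Let $x\in\pre{\mu}{\lambda}$, let $\delta<\mu$ be a limit ordinal, and let $t=(c_\alpha)_{\alpha<\delta}$ be a node of length $\theta_\delta$. We say that $t$ has \markdef{$x$-label} $s\in\pre{\delta}{\lambda}$, and write $\ell_x(t)=s$, if $t$ is coherent and
\[
\partial c_\alpha=[s\res\alpha]-[x\res\alpha]\qquad\text{for all }\alpha<\delta.
\]
There is at most one such $s$. On all other nodes $\ell_x$ is undefined.
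\end{definition}

\begin{proposition}\label{prop:labels}
Let $x,y\in\pre{\mu}{\lambda}$.
\begin{enumerate}
\item\label{labels-1} For every limit $\delta<\mu$ we have $\ell_x(\mathbf 0\res\theta_\delta)=x\res\delta$. For every $\gamma<\mu$, the restriction of $\ell_x$ to the nodes of length at most $\theta_\gamma$ depends only on $x\res\gamma$.
\item\label{labels-2} If $x\mathrel{E}y$, then there is an automorphism $g$ of $(\tr,<)$ such that $\ell_y\circ g=\ell_x$ as partial functions.
\item\label{labels-3} If there is a branch $b$ such that $\ell_y(b\res\theta_\delta)=x\res\delta$ for unboundedly many $\delta<\mu$, then $x\mathrel{E}y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part~\ref{labels-1} is immediate from the definition.

For~\ref{labels-2}, pick $z$ with $(y,x,z)\in C$ and let $e=[(y,x,z)]$, so that $\partial e=[x]-[y]$. Let $b$ be the coherent branch $(e|_\alpha)_{\alpha<\mu}$, and put $g(t)=t+b\res\lh(t)$, with pointwise addition. This is a bijection of $\tr$ which preserves lengths and the order. It sends $(c_\alpha)_{\alpha<\delta}$ to $(c_\alpha+e|_\alpha)_{\alpha<\delta}$, and one of these sequences is coherent exactly when the other is. Finally,
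\[
\partial c_\alpha=[s\res\alpha]-[x\res\alpha]\iff\partial(c_\alpha+e|_\alpha)=[s\res\alpha]-[y\res\alpha].
\]

For~\ref{labels-3}, write $b=(c_\alpha)_{\alpha<\mu}$. By assumption $b$ is coherent and $\partial c_\alpha=[x\res\alpha]-[y\res\alpha]$ for all $\alpha<\mu$. Let $c$ be given by Lemma~\ref{lem:limit}. Then $(\partial c-[x]+[y])|_\alpha=0$ for all $\alpha<\mu$. Restriction to a large enough $\alpha$ is injective on any given finite subset of $\pre{\mu}{\lambda}$, so $\partial c=[x]-[y]$. Let $\chi\colon\ZZ[\pre{\mu}{\lambda}]\to\ZZ$ be the homomorphism sending $[w]$ to $1$ if $w\mathrel{E}x$, and to $0$ otherwise. As $E$ is an equivalence relation, $\chi\circ\partial$ vanishes on $\ZZ[C]$. Hence $\chi([y])=\chi([x])=1$.
\end{proof}

\section{From labelled trees to linear orders}\label{sec:orders}

For each $s\in\pre{<\mu}{\lambda}$ fix a regular uncountable cardinal $\nu_s\le\lambda$ and a stationary set $S_s\subseteq\nu_s$ of ordinals of cofinality $\omega$, in such a way that
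\[
r\ne s\text{ and }\nu_r=\nu_s\quad\Longrightarrow\quad S_r\cap S_s=\emptyset.
\]
This is possible because every stationary subset of a regular uncountable $\nu$ splits into $\nu$ stationary sets. If $\lambda$ is regular, take $\nu_s=\lambda$ for all $s$. If $\lambda$ is singular, divide $\pre{<\mu}{\lambda}$ into $\mu$ pieces of size less than $\lambda$, and use a different, sufficiently large regular cardinal for each piece.

Order $\omega_1\times\ZZ$ lexicographically. Let $G_s$ be the linear order which is the union of consecutive blocks $H^s_\varepsilon$, for $\varepsilon<\nu_s$, where
\[
H^s_\varepsilon\cong\begin{cases}\omega_1\times\ZZ&\text{if }\varepsilon\in S_s,\\ \ZZ&\text{otherwise},\end{cases}
\]
and blocks with larger indices lie further to the \emph{left}. Thus $G_s$ has coinitiality $\nu_s$. If $g_\beta\in H^s_\beta$ for all $\beta<\nu_s$, then for limit $\varepsilon$ the left side of the $\varepsilon$-th cut of $(g_\beta)_{\beta<\nu_s}$ ends with $H^s_\varepsilon$.

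\begin{definition}
A side of a cut \markdef{codes} $s$ if there are a strictly monotone sequence, indexed by an unbounded subset of $\nu_s$ and tending to the cut from that side, and a club $D\subseteq\nu_s$ of limit points of the index set, such that for no $\varepsilon\in D\cap S_s$ is the $\varepsilon$-th cut of the sequence a countable gap.
\end{definition}

\begin{lemma}\label{lem:codes}
A side of countable character codes no $s$, and neither does a left side ending with $\omega_1\times\ZZ$. A right side beginning with $G_r$ codes no $s\ne r$.
\end{lemma}

\begin{proof}
A side which codes $s$ has character $\nu_s>\omega$. By Remark~\ref{rem:club} and the stationarity of $S_s$, \emph{every} $\nu_s$-sequence tending to the cut from that side has, for some $\varepsilon\in S_s$, an $\varepsilon$-th cut which is not a countable gap. In $\omega_1\times\ZZ$, however, all cuts of the sequence $((\gamma,0))_{\gamma<\omega_1}$ are countable gaps.

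Suppose that a side beginning with $G_r$ codes $s\ne r$. Then $\nu_r=\nu_s$, so $S_r\cap S_s=\emptyset$. Choose $g_\beta\in H^r_\beta$ for $\beta<\nu_r$. For every $\varepsilon\in S_s$ we have $\cof(\varepsilon)=\omega$ and $H^r_\varepsilon\cong\ZZ$, so the $\varepsilon$-th cut of $(g_\beta)_{\beta<\nu_r}$ is a countable gap. This is a contradiction.
\end{proof}

For $x\in\pre{\mu}{\lambda}$, define the ordered sum
\[
I_x=\sum_{t\in(\tr,<)}B^x_t,\qquad\text{where}\quad B^x_t=\begin{cases}G_s&\text{if }\ell_x(t)=s,\\ \ZZ&\text{if }\ell_x(t)\text{ is undefined}.\end{cases}
\]
It has size $\lambda$. The \markdef{cone} $I_x[t]$ is the union of the summands indexed by the nodes $t'\supseteq t$. It is convex, and $B^x_t$ is an initial segment of it. Its cofinality is $\omega$, as witnessed by the cones $I_x[t{}^\smallfrown n]$ for $n\in\ZZ$. If a node is the union of an increasing sequence of nodes, then its cone is the intersection of their cones.

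\begin{lemma}\label{lem:orders}
Let $x,y\in\pre{\mu}{\lambda}$.
\begin{enumerate}
\item\label{orders-1} If $x\mathrel{E}y$, then $I_x\cong I_y$.
\item\label{orders-2} There is a strictly increasing sequence $(i_\alpha)_{\alpha<\mu}$ in $I_x$ such that, for every limit $\delta<\mu$, the right side of its $\delta$-th cut begins with $G_{x\res\delta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part~\ref{orders-1} follows from Proposition~\ref{prop:labels}\ref{labels-2}. For~\ref{orders-2}, choose $i_\alpha$ in the summand indexed by $\mathbf 0\res\theta_\alpha$. The points $i_\alpha$ with $\alpha<\delta$ lie to the left of $I_x[\mathbf 0\res\theta_\delta]$. Any point to the left of this cone lies to the left of $I_x[\mathbf 0\res\theta_\alpha]$ for some $\alpha<\delta$, and hence below $i_\alpha$. So the right side of the $\delta$-th cut begins with the summand indexed by $\mathbf 0\res\theta_\delta$, which is $G_{x\res\delta}$ by Proposition~\ref{prop:labels}\ref{labels-1}.
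\end{proof}

Conversely, whatever is coded along a monotone $\mu$-sequence comes, on a club, from a single branch.

\begin{proposition}\label{prop:monotone}
Let $y\in\pre{\mu}{\lambda}$, let $X\subseteq\mu$ be unbounded, and let $(j_\alpha)_{\alpha\in X}$ be strictly monotone in $I_y$. Then there is a branch $b$ such that, for club many $\delta<\mu$:
\begin{enumerate}
\item the $\delta$-th cut of the sequence is a gap;
\item if its far side codes $s$, then $\ell_y(b\res\theta_\delta)=s$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Remark~\ref{rem:club} we may replace $X$ with an unbounded subset whenever convenient. In this proof $\alpha,\alpha',\beta$ range over $X$. Let $t_\alpha$ be the index of the summand containing $j_\alpha$. The sequence $(t_\alpha)$ is weakly monotone.

\smallskip
\emph{Case 1: $(t_\alpha)$ is eventually constant.} We may assume that all $j_\alpha$ lie in one summand. Being uncountable, it is some $G_r$. Let $j_\alpha\in H^r_{\varepsilon_\alpha}$.

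Suppose first that the weakly monotone sequence of ordinals $(\varepsilon_\alpha)$ is not eventually constant. Then it is non-decreasing, and $(j_\alpha)$ is decreasing. For club many $\delta$ the supremum $\varepsilon=\sup_{\alpha<\delta}\varepsilon_\alpha$ is not attained, and then the far side of the $\delta$-th cut ends with $H^r_\varepsilon$.

Otherwise we may assume that all $j_\alpha$ lie in one block, which must be $\omega_1\times\ZZ$. Their first coordinates are not eventually constant, so they are non-decreasing. As before, for club many $\delta$ the far side of the $\delta$-th cut begins with a copy of $\ZZ$.

In both situations the cut is a gap, and its far side codes nothing by Lemma~\ref{lem:codes}. So any branch $b$ works.

\smallskip
\emph{Case 2: $(t_\alpha)$ is not eventually constant.} We may assume that it is strictly monotone. Let $u_\alpha$ be the longest common initial segment of the nodes $t_\beta$ with $\beta\ge\alpha$. The nodes $u_\alpha$ are non-decreasing under inclusion.

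\begin{claim}\label{claim:escape}
The sequence $(u_\alpha)$ is not eventually constant, and for every $\alpha$ there is $\alpha'$ such that $u_{\alpha'}\not\subseteq t_\alpha$.
\end{claim}

\begin{proof}[Proof of the Claim]
Suppose that $u_\alpha=u$ for all large $\alpha$. At most one $t_\beta$ equals $u$, so the integers $t_\beta(\lh(u))$ are defined for all large $\beta$ and form a weakly monotone sequence. As $\mu$ is regular and uncountable, this sequence is eventually constant. Then $u_\alpha\supsetneq u$ for large $\alpha$, a contradiction.

Now suppose that $t_\alpha$ extends every $u_{\alpha'}$. For $\alpha',\beta\ge\alpha$, the node $t_\beta$ lies weakly between $t_\alpha$ and $t_{\max\{\alpha',\beta\}}$, both of which extend $u_{\alpha'}$. By convexity $u_{\alpha'}\subseteq t_\beta$. Hence $u_{\alpha'}=u_\alpha$ for all $\alpha'\ge\alpha$, which we have just excluded.
\end{proof}

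Let $\delta$ be a limit point of $X$ such that for each $\alpha<\delta$ some $\alpha'<\delta$ satisfies $u_{\alpha'}\not\subseteq t_\alpha$. By Claim~\ref{claim:escape} there are club many such $\delta$. Put $v_\delta=\bigcup_{\alpha<\delta}u_\alpha$. This is a node, and the cone $I_y[v_\delta]$ contains $j_\alpha$ exactly when $\alpha\ge\delta$. Moreover, it is the intersection of the convex sets $I_y[u_\alpha]$ for $\alpha<\delta$, and $j_\alpha\in I_y[u_\alpha]$. So no point lies strictly between this cone and all the $j_\alpha$ with $\alpha<\delta$. In other words, $I_y[v_\delta]$ is a segment of the far side adjacent to the $\delta$-th cut.

If $(j_\alpha)$ is decreasing, the far side thus has character $\omega$. If it is increasing, the far side begins with $B^y_{v_\delta}$. In either case the cut is a gap, and by Lemma~\ref{lem:codes} its far side codes $s$ only if $\ell_y(v_\delta)=s$.

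It remains to find $b$. The ordinal $\rho=\sup_\alpha\lh(u_\alpha)\le\theta_\mu$ has cofinality $\mu$. If $\rho=\theta_\mu$, then $b=\bigcup_\alpha u_\alpha$ is a branch. For club many $\delta$ we have $\sup_{\alpha<\delta}\lh(u_\alpha)=\theta_\delta$, that is, $v_\delta=b\res\theta_\delta$, and we are done. If $\rho<\theta_\mu$, then $\theta_\eta<\rho\le\theta_{\eta+1}$ for some $\eta<\mu$, because $\cof(\theta_\gamma)<\mu$ for limit $\gamma<\mu$. For all large $\delta$ we then have $\theta_\eta<\lh(v_\delta)<\theta_{\eta+1}$. So $\ell_y(v_\delta)$ is undefined, and again any $b$ works.
\end{proof}

\section{Recovering cuts from a model}\label{sec:models}

An isomorphism between Ehrenfeucht--Mostowski models need not respect the generating sequences. In this section we show that it still transfers the information coded at certain cuts. For a linear order $J$, let $[J]^n$ be the set of strictly increasing $n$-tuples from $J$. The \emph{order pattern} of a finite tuple is its quantifier-free type in $(J,<)$.

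\begin{definition}\label{def:represented}
A function $R\colon A\times A\to2$ is \markdef{represented in} $J$ if there is a family of fewer than $\mu$ maps $\sigma\colon[J]^{n_\sigma}\to A$, with $n_\sigma<\omega$, whose ranges cover $A$, and such that $R(\sigma(\bar u),\sigma'(\bar v))$ depends only on $\sigma$, $\sigma'$, and the order pattern of $\bar u{}^\smallfrown\bar v$.
\end{definition}

Fix an ordering template of size less than $\mu$, with $m$ and $\varphi$ as in Definition~\ref{def:template}. Since $\varphi$ may be infinitary, we first make the index order homogeneous. Given a linear order $I$, let $F(I)=\QQ(\zeta_i\mid i\in I)$ be the field of rational functions in the indeterminates $\zeta_i$. Compare two monomials by their exponents at the largest index where they differ, and call a polynomial positive if its largest monomial has a positive coefficient. This makes $F(I)$ an ordered field, and $i\mapsto\zeta_i$ is increasing. Put
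\[
M(I)=\EM(F(I)).
\]
Isomorphic orders give isomorphic structures, and $I'\subseteq I$ gives $M(I')\subseteq M(I)$.

\begin{lemma}\label{lem:represented}
Let $A=M(I)^m$, and let $R(a,a')$ be the truth value of $\varphi(a,a')$ in $M(I)$. Then $R$ is represented in $I$. Moreover, there is $\sigma_0\colon I\to A$ such that:
\begin{enumerate}
\item for distinct $i,i'$ we have $R(\sigma_0(i),\sigma_0(i'))=1$ if and only if $i<i'$;
\item for every $a\in A$, the map $i\mapsto R(\sigma_0(i),a)$ is a step function.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $\bar u\in[I]^n$ and a rational function $q$ over $\QQ$ in $n$ variables, write $q(\bar u)$ for $q(\zeta_{u_0},\dots,\zeta_{u_{n-1}})$. Consider all maps
\[
\sigma(\bar u)=\bar t(\bar a_{q_1(\bar u)},\dots,\bar a_{q_p(\bar u)}),
\]
where $\bar t$ is an $m$-tuple of $\tau_1$-terms and $q_1,\dots,q_p$ are such rational functions. There are fewer than $\mu$ of them, and their ranges cover $A$.

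Suppose that $\bar u{}^\smallfrown\bar v$ and $\bar u'{}^\smallfrown\bar v'$ have the same order pattern. The obvious map between the subfields generated by the corresponding indeterminates preserves the order. So the finitely many field elements occurring in $\sigma(\bar u),\sigma'(\bar v)$ have the same order pattern as those occurring in $\sigma(\bar u'),\sigma'(\bar v')$. An increasing bijection between finite subsets of an ordered field extends to a piecewise affine automorphism of the underlying order. This induces an automorphism of $M(I)$ which sends $\sigma(\bar u)$ to $\sigma(\bar u')$ and $\sigma'(\bar v)$ to $\sigma'(\bar v')$, and which preserves $\varphi$. Hence $R$ is represented in $I$.

The map $\sigma_0(i)=\bar a_{\zeta_i}$ belongs to our family and satisfies (1). If $a=\sigma(\bar v)$, the entries of $\bar v$ serve as breakpoints in (2).
\end{proof}

\begin{definition}\label{def:detect}
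Let $R\colon A\times A\to2$, and let $(a_\alpha)_{\alpha\in Z}$ be a sequence in $A$, indexed by a nonempty set of ordinals with no maximum. The sequence \markdef{detects} a cut of $J$ if there are a convex set $U\subseteq J$ meeting both sides of the cut and a map $\pi\colon U\to A$ such that:
\begin{enumerate}
\item for every $d\in A$, the map $u\mapsto R(d,\pi(u))$ is a step function;
\item for every $u\in U$, the sequence $(R(a_\alpha,\pi(u)))_{\alpha\in Z}$ is eventually constant;
\item its eventual value is $0$ for all $u\in U$ on one side of the cut, and $1$ for all $u\in U$ on the other side.
\end{enumerate}
\end{definition}

The next proposition produces detected cuts. Some care is needed because a $\mu$-sequence in a linear order may have no monotone subsequence of length $\mu$.

\begin{proposition}\label{prop:detect}
Let $R\colon A\times A\to2$ be represented in $J$. Let $(a_\alpha)_{\alpha<\mu}$ be such that, for distinct $\alpha$ and $\beta$, $R(a_\alpha,a_\beta)=1$ if and only if $\alpha<\beta$. Then there are an unbounded $X\subseteq\mu$, a finite set $K$, and strictly monotone sequences $(j^k_\alpha)_{\alpha\in X}$ in $J$, for $k\in K$, with the following property. For club many $\delta<\mu$ there is $k\in K$ such that $(a_\alpha)_{\alpha\in X\cap\delta}$ detects the $\delta$-th cut of $(j^k_\alpha)_{\alpha\in X}$.
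\end{proposition}

\begin{proof}
As $\mu$ is regular, there are an unbounded $X_0\subseteq\mu$ and a single map $\sigma\colon[J]^n\to A$ from the representation such that $a_\alpha=\sigma(\bar\jmath_\alpha)$ for all $\alpha\in X_0$, where $\bar\jmath_\alpha=(j^0_\alpha,\dots,j^{n-1}_\alpha)$. After shrinking $X_0$ at most $n$ times, each coordinate $(j^k_\alpha)_{\alpha\in X_0}$ is constant, or strictly monotone, or \emph{wild}. The last term means that it is neither constant nor strictly monotone on any unbounded set. Let $K$ be the set of strictly monotone coordinates.

\begin{claim}\label{claim:separate}
Let $k,l<n$ with $k\notin K$, and let $X,Y\subseteq X_0$ be unbounded. There are unbounded $X'\subseteq X$ and $Y'\subseteq Y$ such that the order pattern of $(j^k_\alpha,j^l_\beta)$ is the same for all $(\alpha,\beta)\in X'\times Y'$.
\end{claim}

\begin{proof}[Proof of the Claim]
If the $k$-th coordinate is constant, it is enough to shrink $Y$. So assume that it is wild. We first find $p\in J$ such that both
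\[
X^-=\{\alpha\in X\mid j^k_\alpha<p\}\qquad\text{and}\qquad X^+=\{\alpha\in X\mid j^k_\alpha>p\}
\]
are unbounded. Suppose that there is none. Each value of the coordinate is taken only boundedly often, so for every $\alpha\in X$ one of the sets $\{\beta\in X\mid j^k_\beta\le j^k_\alpha\}$ and $\{\beta\in X\mid j^k_\beta\ge j^k_\alpha\}$ is bounded. The same alternative holds for unboundedly many $\alpha$. Using the regularity of $\mu$, choose $\mu$ of these recursively, each one above the bounded sets attached to the earlier ones. This gives a strictly monotone subsequence, a contradiction.

Now if $j^l_\beta\ge p$ for unboundedly many $\beta\in Y$, let $Y'$ consist of these $\beta$ and let $X'=X^-$. Otherwise let $Y'=\{\beta\in Y\mid j^l_\beta<p\}$ and $X'=X^+$.
\end{proof}

Applying Claim~\ref{claim:separate} finitely many times, we get unbounded $X,Y\subseteq X_0$ which work for all $k\notin K$ and all $l<n$. Let $\delta<\mu$ be a limit point of both $X$ and $Y$. For $k\in K$, let $\mathfrak c_k$ be the $\delta$-th cut of $(j^k_\alpha)_{\alpha\in X}$. We show that one of these cuts is detected.

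Pick $\beta_0\in Y\cap\delta$ and $\beta_1\in Y\setminus\delta$. For $l<n$, let $W_l$ be the closed interval with endpoints $j^l_{\beta_0}$ and $j^l_{\beta_1}$, and put
\[
P=[J]^n\cap\prod_{l<n}W_l.
\]
Let $\bar w\in P$ and $\alpha\in X\cap\delta$. If $k\notin K$, then $j^k_\alpha$ compares in the same way with the two endpoints of $W_l$. So the order pattern of $(j^k_\alpha,w_l)$ depends on neither $\alpha$ nor $\bar w$. If $k\in K$, then for all large $\alpha\in X\cap\delta$ we have $w_l<j^k_\alpha$ if $w_l$ is on the left of $\mathfrak c_k$, and $w_l>j^k_\alpha$ if it is on the right. Therefore $R(a_\alpha,\sigma(\bar w))$ has an eventual value $h(\bar w)$ as $\alpha$ increases in $X\cap\delta$. This value depends only on the positions of the entries of $\bar w$ relative to the cuts $\mathfrak c_k$.

We have $h(\bar\jmath_{\beta_0})=0$ and $h(\bar\jmath_{\beta_1})=1$. Any two elements of $P$ can be joined within $P$ by changing one entry at a time. Indeed, their coordinatewise maximum is in $P$, and it is reached from either of them by raising the entries from the last to the first. So there are $\bar w,\bar w'\in P$ which differ only in one entry, say $w_l<w'_l$, and satisfy $h(\bar w)\ne h(\bar w')$.

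For $u\in[w_l,w'_l]$, let $\bar w[u]\in P$ be the result of replacing $w_l$ with $u$. The cuts $\mathfrak c_k$ divide $[w_l,w'_l]$ into finitely many nonempty convex pieces, and $u\mapsto h(\bar w[u])$ is constant on each of them. Hence it takes different values on two adjacent pieces, separated by some $\mathfrak c_k$. Let $U$ be the union of these two pieces, and let $\pi(u)=\sigma(\bar w[u])$. Conditions (2) and (3) of Definition~\ref{def:detect} hold by construction. For (1), write $d=\sigma'(\bar v)$ and take the entries of $\bar v$ as breakpoints.
\end{proof}

A detected gap inherits the label of the cut which detects it.

\begin{proposition}\label{prop:transfer}
Let $I$ and $J$ be linear orders, let $R\colon A\times A\to2$, and let $\sigma_0\colon I\to A$ be such that $i\mapsto R(\sigma_0(i),a)$ is a step function for every $a\in A$. Let $(i_\alpha)_{\alpha\in Z}$ be a strictly increasing sequence with no last term, tending to a cut of $I$ whose right side begins with $G_s$. Suppose that $(\sigma_0(i_\alpha))_{\alpha\in Z}$ detects a gap $\mathfrak c$ of $J$, one side of which has character $\omega$. Then the other side of $\mathfrak c$ codes $s$.
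\end{proposition}

\begin{proof}
Let $U$ and $\pi$ witness the detection. Reversing $J$ if necessary, assume that the left side of $\mathfrak c$ has character $\omega$. Let $U^-$ and $U^+$ be the parts of $U$ on the left and on the right of $\mathfrak c$. Replacing $R$ with $1-R$ if necessary, assume that the eventual value in Definition~\ref{def:detect} is $0$ on $U^-$ and $1$ on $U^+$.

Put $\nu=\nu_s$. For $\beta<\nu$, pick $g_\beta\in H^s_\beta$ in the given copy of $G_s$, and consider the step function
\[
h_\beta\colon U\to2,\qquad h_\beta(u)=R(\sigma_0(g_\beta),\pi(u)).
\]
The sequences $(i_\alpha)$ and $(g_\beta)$ tend to the same gap of $I$ from opposite sides. By Remark~\ref{rem:step}, applied in $I$, for every $u\in U$ there is $\beta(u)<\nu$ such that
\begin{equation}\label{eq:limit}
\beta\ge\beta(u)\quad\Longrightarrow\quad h_\beta(u)=\begin{cases}0&\text{if }u\in U^-,\\1&\text{if }u\in U^+.\end{cases}
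\end{equation}
Since $\nu$ is regular and uncountable, there is $\beta^*<\nu$ such that all $h_\beta$ with $\beta\ge\beta^*$ vanish on a fixed countable cofinal subset of $U^-$. By Remark~\ref{rem:step}, now applied in $J$, for every $\beta\ge\beta^*$ there is $p_\beta\in U^+$ such that
\begin{equation}\label{eq:overspill}
h_\beta(u)=0\qquad\text{for all }u\in U^+\text{ with }u\le p_\beta.
\end{equation}
Comparing \eqref{eq:limit} and \eqref{eq:overspill}, we see that $p_\beta<u$ whenever $u\in U^+$ and $\beta\ge\max\{\beta^*,\beta(u)\}$. By regularity there is an unbounded $Q\subseteq\nu\setminus\beta^*$ such that $(p_\beta)_{\beta\in Q}$ is strictly decreasing, and this sequence tends to $\mathfrak c$.

Let $D$ be the club of all limit points $\varepsilon<\nu$ of $Q$ such that $\beta(p_\gamma)<\varepsilon$ for every $\gamma\in Q\cap\varepsilon$. Fix $\varepsilon\in D\cap S_s$, and suppose towards a contradiction that the $\varepsilon$-th cut $\mathfrak c'$ of $(p_\beta)_{\beta\in Q}$ is a countable gap. Its left side meets $U^+$, as it contains $p_\beta$ for $\beta\in Q\setminus\varepsilon$. So we can choose a countable $V_0\subseteq U^+$ which is cofinal in the left side of $\mathfrak c'$, and a countable $V_1\subseteq\{p_\gamma\mid\gamma\in Q\cap\varepsilon\}$ which is coinitial in the right side. As $\beta$ increases in $Q\cap\varepsilon$, the eventual value of $h_\beta(u)$ is $0$ for $u\in V_0$ by \eqref{eq:overspill}, and $1$ for $u\in V_1$ by \eqref{eq:limit}.

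Now look at the $\varepsilon$-th cut of $(g_\beta)_{\beta<\nu}$ in $I$. Since $\varepsilon\in S_s$, its left side has cofinality $\omega_1$. The step functions $i\mapsto R(\sigma_0(i),\pi(u))$, for $u\in V_0\cup V_1$, have countably many breakpoints altogether. Choose $i^*$ on the left side, above all the breakpoints which lie on that side. For each $u\in V_0\cup V_1$ and all large $\beta<\varepsilon$, the interval $[i^*,g_\beta]$ contains no breakpoint of the function corresponding to $u$, and so
\[
R(\sigma_0(i^*),\pi(u))=h_\beta(u).
\]
Hence the step function $u\mapsto R(\sigma_0(i^*),\pi(u))$ equals $0$ on $V_0$ and $1$ on $V_1$. This contradicts Remark~\ref{rem:step} at the gap $\mathfrak c'$. Therefore $(p_\beta)_{\beta\in Q}$ and $D$ witness that the right side of $\mathfrak c$ codes $s$.
\end{proof}

\section{Completeness of isomorphism}\label{sec:completeness}

We can now prove the general result, which does not mention first-order theories.

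\begin{theorem}\label{thm:general}
Let $\tau$ be countable, and fix an ordering template for $\tau$ of size less than $\mu$. For every $\lambda$-analytic equivalence relation $E$ on $\pre{\mu}{\lambda}$ there is a continuous $f\colon\pre{\mu}{\lambda}\to\Mod^\lambda_\tau$ such that each $f(x)$ is isomorphic to some $\EM(J)$, and
\[
x\mathrel{E}y\iff f(x)\cong f(y).
\]
\end{theorem}

\begin{proof}
Let $I_x$ be the orders constructed from $E$ in Sections~\ref{sec:chains} and~\ref{sec:orders}. Each $M(I_x)$ has size $\lambda$. We first choose copies $f(x)\in\Mod^\lambda_\tau$ of these structures continuously.

Let $B$ be the sum, in some fixed order, of $\ZZ$ and all the $G_s$, and let $I^*=\sum_{t\in\tr}B$. Every $I_x$ is naturally a suborder of $I^*$, so $M(I_x)\subseteq M(I^*)$. Since $|I^*|=\lambda$, we can write $I^*$ as an increasing union $\bigcup_{\gamma<\mu}I^*_\gamma$, where $|I^*_\gamma|<\lambda$ and $I^*_\gamma$ meets only summands indexed by nodes of length at most $\theta_\gamma$. The structure $M^\gamma_x=M(I_x\cap I^*_\gamma)$ has size less than $\lambda$, and by Proposition~\ref{prop:labels}\ref{labels-1} it depends only on $x\res\gamma$. Moreover, $M(I_x)$ is the increasing union of the $M^\gamma_x$.

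Well-order the elements of $M(I_x)$ by the least $\gamma$ such that they belong to $M^\gamma_x$, breaking ties by a fixed well-order of $M(I^*)$. Each $M^\gamma_x$ is an initial segment, so the order type is $\lambda$. Let $f(x)$ be the resulting copy of $M(I_x)$ on $\lambda$. Given $\xi<\lambda$, choose $\gamma$ such that $M^\gamma_x$ contains the first $\xi$ elements. If $x'\res\gamma=x\res\gamma$, then $f(x')$ and $f(x)$ agree on $\xi$. Thus $f$ is continuous.

If $x\mathrel{E}y$, then $I_x\cong I_y$ by Lemma~\ref{lem:orders}\ref{orders-1}, and so $f(x)\cong f(y)$.

Conversely, suppose that $M(I_x)\cong M(I_y)$. Let $A$, $R$, and $\sigma_0$ be given by Lemma~\ref{lem:represented} for $I_x$. By the same lemma for $I_y$, and because the isomorphism preserves $\varphi$, the function $R$ is also represented in $I_y$. Let $(i_\alpha)_{\alpha<\mu}$ be as in Lemma~\ref{lem:orders}\ref{orders-2}, and put $a_\alpha=\sigma_0(i_\alpha)$. Proposition~\ref{prop:detect}, with $J=I_y$, gives an unbounded $X\subseteq\mu$ and finitely many strictly monotone sequences $(j^k_\alpha)_{\alpha\in X}$ in $I_y$, for $k\in K$. For each of them, Proposition~\ref{prop:monotone} gives a branch $b_k$. Let $D\subseteq\mu$ be a club on which the conclusions of all these applications hold.

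Let $\delta\in D$ have cofinality $\omega$. For some $k\in K$, the sequence $(a_\alpha)_{\alpha\in X\cap\delta}$ detects the $\delta$-th cut of $(j^k_\alpha)_{\alpha\in X}$. This cut is a gap by Proposition~\ref{prop:monotone}, and its near side has character $\omega$. The sequence $(i_\alpha)_{\alpha\in X\cap\delta}$ tends to a cut of $I_x$ whose right side begins with $G_{x\res\delta}$. By Proposition~\ref{prop:transfer}, the far side of the detected gap codes $x\res\delta$. By Proposition~\ref{prop:monotone} again,
\[
\ell_y(b_k\res\theta_\delta)=x\res\delta.
\]
There are unboundedly many such $\delta$ and $K$ is finite, so a single $k$ works unboundedly often. Proposition~\ref{prop:labels}\ref{labels-3} now gives $x\mathrel{E}y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each of the three cases, Theorem~\ref{thm:templates} provides an ordering template for $T$ of size less than $\mu$. Apply Theorem~\ref{thm:general}.
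\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Here $\mu=\lambda>2^{\aleph_0}$. If $T$ is neither classifiable nor strictly stable, then it falls under Theorem~\ref{thm:main}. If $T$ is classifiable, then $\cong^\lambda_T$ is bianalytic by a theorem of Friedman, Hyttinen, and Kulikov~\cite{FHK14}. To see that it is not complete, recall from the same work that there is a $\lambda$-analytic set $N\subseteq\pre{\lambda}{\lambda}$ which is not bianalytic, and that bianalytic sets are closed under $\lambda^+$-Borel preimages. The equivalence relation whose only nontrivial class is $N$ is $\lambda$-analytic, and it cannot be reduced to a relation with bianalytic classes.
\end{proof}

\section{Final remarks and open questions}

For regular $\lambda$, Theorem~\ref{thm:main} shows that reducibility draws no distinction among countable unstable theories: their isomorphism relations are all continuously bireducible. If also $\lambda>2^{\aleph_0}$, the superstable non-classifiable theories have this same degree, and the classifiable theories lie strictly below it.

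Our proof needs $\cof(\lambda)>\omega$ from its first step. Along a sequence of length $\omega$ the supports of coherent chains can grow without bound, and Lemma~\ref{lem:limit} fails. This is the same difference between short and long limits that separates the classical Baire hierarchy from the generalized one in~\cite{MRP24}. In view of Theorem~\ref{thm:classical}, some such failure is unavoidable at $\lambda=\omega$.

Theorem~\ref{thm:general} also applies to any strictly stable theory with an ordering template of size less than $\mu$. By the independence result of~\cite{HK15}, completeness cannot be proved for all strictly stable theories. We do not know whether templates account for all the cases where it can.

\begin{question}
Is it consistent that, for some regular $\lambda=2^{<\lambda}>2^{\aleph_0}$, the relation $\cong^\lambda_T$ is complete only for those countable complete theories $T$ which have an ordering template of size less than $\lambda$?
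\end{question}

The bound $\cof(\lambda)>2^{\aleph_0}$ in the case of DOP comes from the choice of a single map $\sigma$ at the beginning of the proof of Proposition~\ref{prop:detect}.

\begin{question}
Let $\lambda$ be a singular strong limit cardinal with $\omega<\cof(\lambda)\le2^{\aleph_0}$, and let $T$ be a countable superstable theory with DOP. Is $\cong^\lambda_T$ complete?
\end{question}

\end{document}
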